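\documentclass{amsart}
\usepackage[inner=3cm,outer=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\epsilon}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\fc}{\mathfrak{c}}

\title{Finite Difference Schemes for the Einstein Equations over Infinite Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

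\begin{document}

\begin{abstract}
We prove that Minkowski space is globally nonlinearly stable for a class of explicit finite difference schemes for the Einstein vacuum equations in harmonic gauge. The schemes combine centered differences, Kreiss--Oliger dissipation and a Runge--Kutta method, and may have any odd order $p$. Discretization breaks both the gauge condition and the Lorentz symmetry on which the continuous theory rests. We show that enough of the weak null structure survives. For small asymptotically flat data, without symmetry and with a smallness threshold independent of the mesh size $h$, the iterates exist for all time, decay, and approximate the exact metric with error $O(h^{p-})$ uniformly in space and time.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
We study explicit finite difference approximations of the Einstein vacuum equations in harmonic coordinates. For a metric $g=\eta+\phi$ on $[1,\infty)\times\R^3$, where $\eta=\operatorname{diag}(-1,1,1,1)$, these equations read
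\begin{equation}\label{E}
\begin{cases}
\EE[\phi]:=g^{\alpha\beta}\dd_\alpha\dd_\beta\phi-F(g)(\dd\phi,\dd\phi)=0,\\
(\phi,\dd_t\phi)|_{t=1}=(\phi_0,k_0),
\end{cases}
\end{equation}
with $F_{\mu\nu}=2g^{\alpha\beta}g^{\gamma\delta}(\dd_\gamma g_{\alpha\mu}\dd_\delta g_{\beta\nu}-\Gamma_{\mu\alpha\gamma}\Gamma_{\nu\beta\delta})$. Under the gauge condition $\Gamma_\mu:=g^{\alpha\beta}\Gamma_{\mu\alpha\beta}=0$ one has $\EE[\phi]=-2\operatorname{Ric}(g)$. This system and its generalizations underlie many codes of numerical relativity \cite{LSKOR,P}. Their stability theory, surveyed in \cite{ST}, deals mainly with linearized equations; see in particular \cite{CHH}. Strang's argument \cite{S} turns linear stability into convergence on a bounded time interval, and a convergence analysis for a radial Einstein--scalar system is given in \cite{DR}. Gravitational waves, however, are read off far from their source and hence after a long time. We show that for small data a fixed grid can be run forever, with an error bound that does not depend on time. The schemes are defined in Section \ref{sec:scheme}, where the result is stated as Theorem \ref{main}.

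For the continuous equations, the global stability of Minkowski space is due to Christodoulou and Klainerman \cite{CK}, and in harmonic gauge to Lindblad and Rodnianski \cite{LR}. It depends on the precise form of the nonlinearity, since general quadratic terms cause blow-up from arbitrarily small data \cite{J}. To our knowledge it has remained open whether this theorem holds for any difference scheme on a uniform grid. The closest result we know is that of Carles and Su \cite{CS}, who use a vector field to prove uniform in time error estimates for a time splitting of the defocusing nonlinear Schr\"odinger equation. In computations one can also compactify the spacetime and solve a different system on a bounded region \cite{Hu}.

There are two obstacles on the grid. First, the proof in \cite{LR} uses the identity $\Gamma_\mu=0$ to remove the worst interactions. The scheme violates this identity, and its truncation error contains quadratic terms with no null structure. Second, decay comes from the Lorentz and scaling vector fields, which do not act on a lattice. For the first obstacle, we arrange the components of $\phi$ in a triangular hierarchy which does not use the gauge condition. The condition is then needed for one component, for the exact solution only, and the comparison with that solution is used for this purpose only up to time $h^{-1/2}$. For the second, we prove a local smoothing lemma for the scheme. It allows us to extend the iterates to a smooth solution of a modified equation, with a remainder that decays in spacetime. We estimate this extension in norms that follow the spreading of the wave front caused by the numerical dissipation.

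We use Klainerman's vector fields \cite{Kl}, Alinhac's ghost weight \cite{Al}, the weights and the subtraction of the mass from \cite{LR}, and Lie derivatives as in \cite{L}. The hierarchy is a form of the signature count of \cite{CK}, and related triangular structures are exploited in \cite{HV,Ke}. Vector field estimates that are uniform in a viscosity appear in \cite{CLLM}. Modified equations are classical \cite{HLW,WH}.

\subsection{Theoretical background}
Write $r=|x|$, $\omega=x/r$ and $L=\dd_t+\omega\cdot\na$. Here $\na$ is the spatial gradient, while $\dd$ denotes the spacetime gradient. Near the light cone $\dd\phi$ decays at best like $t^{-1}$, which is not integrable. Derivatives tangent to the cone decay faster, but \eqref{E} has quadratic terms containing none of them. The weak null structure consists in the fact that these terms form a triangular system, whose diagonal involves only $\phi(L,L)$. The gauge condition gives extra decay for precisely that component.

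Fix $0<\gamma\le 1/2$ and a smooth function $0\le\chi\le1$ with $\chi=0$ on $(-\infty,1/4]$ and $\chi=1$ on $[1/2,\infty)$. The long range field of a mass $M$ is
\[
(\phi_M)_{\mu\nu}=\chi(r/t)\frac{2M}{r}\delta_{\mu\nu}.
\]
We call smooth data \emph{$(\eps,K)$-admissible} if they satisfy the vacuum constraint equations and $\Gamma_\mu=0$ at $t=1$, and if for some $|M|\le\eps$ the quantities
\begin{equation}\label{data}
\sup_x\ \langle x\rangle^{1+\gamma+j}\bigl(|\na^j(\phi_0-\phi_M(1))|+\langle x\rangle|\na^jk_0|\bigr)
\end{equation}
are finite for all $j$ and at most $\eps$ for $j\le K$. The following is essentially the theorem of \cite{LR}. We need it in our own norms, so it is obtained again in Section \ref{sec:proof}.

\begin{theorem}\label{cts}
If $K$ is large and $\eps$ is small, then for $(\eps,K)$-admissible data \eqref{E} has a global smooth solution. It satisfies $\Gamma_\mu=0$ and $\operatorname{Ric}(g)=0$, and $\phi\to0$ uniformly as $t\to\infty$.
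\end{theorem}

\subsection{The scheme}\label{sec:scheme}
Fix an integer $m\ge1$ and constants $\sigma,\lambda>0$, and put $p=2m-1$. Write \eqref{E} as
\begin{equation}\label{first}
\dd_t\phi=k,\qquad
\dd_tk=-\frac1{g^{00}}\Bigl(2g^{0j}\dd_jk+g^{ij}\dd_i\dd_j\phi-F(g)\bigl((k,\na\phi),(k,\na\phi)\bigr)\Bigr).
\end{equation}
On $h\Z^3$, replace $\dd_j$ and $\dd_j^2$ by the standard centered differences of an order at least $2m$, and mixed derivatives by products of first differences. Call the resulting right-hand side $\mathsf F_h$. With $D_j^\pm$ the one-sided difference quotients, add Kreiss--Oliger dissipation \cite{KO}:
\begin{equation}\label{semi}
\frac{d}{dt}(\phi,k)=\mathsf F_h(\phi,k)-\sigma h^{p}\sum_{j=1}^3(-D_j^+D_j^-)^m(\phi,k).
\end{equation}
The iterates $(\phi^n,k^n)$ at the times $t_n=1+n\lambda h$ are obtained by applying to \eqref{semi} an explicit Runge--Kutta method of order at least $p$, starting from the restriction of the data to the grid.

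Let $\mathsf R$ be the stability polynomial of the method, let $-\varpi(\xi)^2$ be the symbol of the discrete Laplacian for $h=1$, and let $d(\xi)=\sum_j(2\sin(\xi_j/2))^{2m}$. We assume that the scheme for the flat wave equation is dissipative of order $2m$ in the sense of Kreiss \cite{Kr}: for some $c_*>0$,
\begin{equation}\label{kreiss}
\bigl|\mathsf R\bigl(\lambda(\pm i\varpi(\xi)-\sigma d(\xi))\bigr)\bigr|\le1-c_*|\xi|^{2m},\qquad\xi\in[-\pi,\pi]^3.
\end{equation}
The left side is $e^{-\lambda\sigma d(\xi)}+O(|\lambda\xi|^{2m})$, so this holds for every $\sigma>0$ once $\lambda$ is small. It also holds for $m=2$, fourth order differences and the classical fourth order method whenever $\lambda\le1/2$ and $\sigma\le1/16$. Indeed, the argument of $\mathsf R$ then lies in the left half-disc of radius $5/2$, which is contained in the stability region.

\begin{theorem}\label{main}
Assume \eqref{kreiss} and let $\delta_0>0$. There exist $K$ and $\eps,h_0,C>0$ such that for all $(\eps,K)$-admissible data and all $0<h\le h_0$ the iterates are defined for every $n\ge0$ and satisfy
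\begin{equation}\label{decay}
|\phi^n(x)|\le C\eps(t_n+|x|)^{-1/2+\delta_0},\qquad
|k^n(x)|+|D^+\phi^n(x)|\le C\eps(t_n+|x|)^{-1+\delta_0}.
\end{equation}
Moreover, if $\phi$ is the solution of Theorem \ref{cts}, then for all $n\ge0$ and $x\in h\Z^3$,
\begin{align}
|\phi^n(x)-\phi(t_n,x)|+|k^n(x)-\dd_t\phi(t_n,x)|&\le Ch^{p-\delta_0},\label{uniform}\\
(t_n+|x|)\,|k^n(x)-\dd_t\phi(t_n,x)|&\le Ch^pt_n^{1+\delta_0}.\label{waveform}
\end{align}
\end{theorem}

Estimate \eqref{waveform} says that the error in the waveform $r\dd_t\phi$ grows at most almost linearly in time. No constraint damping is used. The proof does use that the dissipation enters at the leading order of the truncation error. It therefore does not cover the common choice of a dissipation that is smaller than the truncation error, or schemes without dissipation. We also do not treat artificial outer boundaries.

Section \ref{sec:linear} sets up the norms. The triangular structure is established in Section \ref{sec:bilinear}, and leads in Section \ref{sec:energy} to energy estimates that are uniform in the dissipation. In Section \ref{sec:rep} we pass from the iterates to the modified equation, whose error terms are bounded in Section \ref{sec:local}. Theorem \ref{main} is proved in Section \ref{sec:proof}.

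\section{Weighted spaces and linear estimates}\label{sec:linear}
Set $s=t+r$ and fix
\[
0<b\le\min\Bigl\{\frac\gamma2,\frac1{100m},\frac{\delta_0}{6p}\Bigr\},\qquad c=\frac b8,\qquad\delta=\frac c{20m}.
\]
Implicit constants may depend on these parameters, on the scheme and on the number of derivatives, but not on $\eps$, $h$ or time. We take $\eps$ small, put $\eps_1=\eps^{3/4}$, and then take $h$ small. In particular $h^c\le\eps$.

Write $\mathsf R(z)=e^z(1+\alpha_0z^{2m}+O(z^{2m+1}))$ and define
\[
\cA=\sigma\sum_j(-\dd_j^2)^m-\alpha_0\lambda^p\Delta^m .
\]
The left side of \eqref{kreiss} equals $1-\lambda\cA(\xi)+O(|\xi|^{2m+1})$, where $\cA(\xi)$ is the symbol of $\cA$. Hence $\cA(\xi)\gtrsim|\xi|^{2m}$.

\subsection{Weights}
Let $\kappa=h^p$ for the scheme and $\kappa=0$ for the continuous equation. The width of the wave front is
\[
\ell(t)=(1+\Lambda\kappa t)^{1/2m},
\]
where $\Lambda\ge1$ is a constant fixed in Section \ref{sec:energy}, and $\Lambda\kappa\le1$. Then
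\begin{equation}\label{ell}
1\le\ell\le\sqrt{2t},\qquad \frac{\dot\ell}\ell=\frac\Lambda{2m}\kappa\ell^{-2m}\le\frac1t .
\end{equation}
Let $\Theta\ge0$ be smooth, convex and nondecreasing, constant near $0$, with $\Theta(z)=z$ for $z\ge1/2$. Put
\[
q=t\Theta(r/t)-t,\qquad\rho=(\ell^2+q^2)^{1/2}.
\]
Thus $q=r-t$ for $r\ge t/2$, and convexity gives $|\na q|\le-\dd_tq$ everywhere. Also $\rho\lesssim s$, and $\rho\simeq s$ outside the zone $t/2\le r\le2t$.

Choose smooth functions $W_\pm>0$ with $W_\pm'>0$ and $zW_\pm'\ge-2bW_\pm$ as follows. The function $W_+$ is a multiple of $|z|^{-b}$ for $z\le-1$ and of $z^{1+\gamma}$ for $z\ge1$. The function $W_-$ is a multiple of $|z|^{-2b}$ and of $z^{1+\gamma-b}$ on these half-lines. Define
\[
w_4=\ell^{-4b}W_+(q/\ell),\qquad w_0=\dots=w_3=\ell^{-4b}W_-(q/\ell),\qquad\|f\|_w^2=\int_{\R^3}|f|^2w\,dx.
\]
Each weight satisfies $\rho^{-4b}\lesssim w\lesssim s^{3/2}$ and $|\na^jw|\lesssim\rho^{-j}w$. Since $w_0\simeq(\ell/\rho)^bw_4$, we have
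\begin{equation}\label{gain}
\|(\rho/s)^{1/2}f\|_{w_i}\lesssim t^{-2c}\|f\|_{w_4}\qquad(i\le3).
\end{equation}

\subsection{Vector fields and rank}
Let $Z$ range over the translations $\dd_\alpha$, the rotations, the boosts $\Omega_{0j}=t\dd_j+x_j\dd_t$ and the scaling $S=t\dd_t+x\cdot\na$. On tensors, $S$ acts componentwise and the other fields act as Lie derivatives. For a word $I$, let $\ell_I$ be $\ell$ raised to the number of translations in $Z^I$. We regard $\dd f$ as the list of tensors $\dd_\alpha f$. For $r\ge t/2$ write
\begin{equation}\label{split}
\dd_\alpha=-L_\alpha\dd_t+\db_\alpha,\qquad(L_\alpha)=(-1,\omega).
\end{equation}
The derivatives $\db_\alpha$ are tangent to the outgoing cones. For $r<t/2$ we set $\db=0$.

Complete $L$ to a frame by an orthonormal pair $e_1,e_2$ tangent to the spheres and by $\underline L=\dd_t-\dd_r$. Give $L$, $e_A$, $\underline L$ the \emph{ranks} $0$, $1$, $2$. The rank of a frame component $X(U,V)$ of a symmetric tensor is the sum of the ranks of $U$ and $V$. For $0\le i\le4$, let $\pi_i(\omega)$ be the projection onto the components of rank at most $i$, and set
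\[
\Pi_i=\chi(r/t)\pi_i+(1-\chi(r/t))\operatorname{Id}.
\]
Thus $\pi_0$ retains only $X(L,L)$, while $\Pi_4=\operatorname{Id}$. Define pointwise
\begin{gather*}
|f|_N=\sum_{|I|\le N}\ell_I|Z^If|,\qquad
|f|_{N,i}=\sum_{|I|\le N}\ell_I|\Pi_iZ^If|+\frac\rho s|f|_N,\\
[f]_{N,i}=|\dd f|_{N,i}+\rho^{-1}|f|_{N,i},\qquad[f]_N=[f]_{N,4}.
\end{gather*}
Since $[Z,\dd_\alpha]$ is a constant combination of translations, $Z^I\dd$ and $\dd Z^I$ give equivalent norms.

Call $v$ \emph{decaying} if $\dd^\alpha v=O(r^{-1-\gamma-|\alpha|})$ as $r\to\infty$, locally uniformly in $t$, for all derivatives that occur. This qualitative condition makes the norms below finite and continuous in time, and justifies integration by parts.

\begin{lemma}\label{basic}
Let $w$ be one of the weights $w_j$.
\begin{enumerate}
\item[(I)] $s|\db f|\lesssim|f|_1$ and $\rho|\dd f|_{N,i}\lesssim|f|_{N+1,i}$.
\item[(II)] $[f]_{N,i}\lesssim s^{-1}\rho^{-1/2+2b}\|[f]_{N+3,i}\|_w$.
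\item[(III)] $\|\rho^{-1}f\|_w\lesssim\|\na f\|_w$ if $f$ is decaying.
\end{enumerate}
\end{lemma}
\begin{proof}
(I) The first bound follows from $sL=S+\omega^j\Omega_{0j}$ and the use of rotations. For the second it suffices to take $N=0$. The factor $\ell$ is built into the norm, so we must bound $|q||\Pi_i\dd f|$. For $i=4$, and hence for all $i$ when $r<t/2$, this is the standard estimate $|t-r||\dd f|\lesssim|f|_1$. For $r\ge t/2$ use \eqref{split}, the bound $|q||\db f|\lesssim\frac\rho s|f|_1$, and the identity $(t^2-r^2)\dd_t=tS-x^j\Omega_{0j}$. The Lie and componentwise actions of the combination $\omega^j\Omega_{0j}$ differ by the generator of the boost in the direction $\omega$. This generator is diagonal in our frame, so it commutes with $\pi_i$. The claim follows.

(II) We show that $|f|_{0,i}\lesssim s^{-1}(\rho w)^{-1/2}\||f|_{3,i}\|_w$, also when $w$ is multiplied by powers of $\rho$ and $s$. For $t/2\le r\le2t$, apply Sobolev's inequality to $\pi_if$ on the product of $\mathbb S^2$ with a radial interval of length $\simeq\rho$ in $r\ge t/2$. The weight is comparable to a constant there. The projection $\pi_i$ commutes with $\dd_r$ and with the rotations, and $\rho\dd_r$ is controlled by (I). Elsewhere apply Sobolev's inequality on a ball of radius $\simeq s\simeq\rho$. The term $\frac\rho s|f|$ is covered by the case $i=4$. Now apply the result to $\ell_IZ^I\dd f$ with weight $w$ and to $\ell_IZ^If$ with weight $\rho^{-2}w$.

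(III) Up to equivalence we may replace $q$ by $r-t$. Let $G$ be the primitive of $\rho^{-2}w$ in $q$ which vanishes at $-\infty$. Since $1+\gamma-b>1$, we have $G\simeq w/\rho$. Then $\int G'|f|^2r^2dr\le2\int G|f||\dd_rf|r^2dr$, and we conclude by Cauchy--Schwarz.
\end{proof}

\subsection{Dissipation}
Boosts turn spatial derivatives into time derivatives, which the dissipation does not control. We convert them back by the identity
\begin{equation}\label{dt}
(t^2+r^2)\dd_t=tS+x^j\Omega_{0j}-2t\,x\cdot\na .
\end{equation}
We write $\fc_a$ for any coefficient satisfying $|\dd^\alpha\fc_a|\lesssim s^{-a-|\alpha|}$. It is scalar if $a=0$, and may be a matrix otherwise.

\begin{lemma}\label{comm}
The difference $Z^I\na^j\dd v-\na^j\dd Z^Iv$ is a sum of terms $\fc_a\na^{j-a}\dd Z^{I'}v$ with $0\le a\le j$, $\ell_{I'}=\ell_I$ and $|I'|\le|I|$. When $a=0$ we have $|I'|<|I|$.
\end{lemma}
\begin{proof}
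Each commutation uses up a field other than a translation and creates at most one time derivative. So the difference is a sum of terms $\fc_a\dd_t^e\na^{j-a-e}\dd Z^{I'}v$ with $a=0$, $|I'|<|I|$ and $e+|I'|\le|I|$. If $e\ge1$, apply \eqref{dt} to one factor $\dd_t$ and commute the new field inwards. Each resulting term either has the same $a$ and $I'$ and a smaller $e$, or has a larger $a$ and no larger value of $e+|I'|$. Since $a+e\le j$, the process terminates.
\end{proof}

For a weight $w$ put
\[
\sd(f)^2=\kappa\sum_{j=0}^m\ell^{2j-2m}\|\na^jf\|_w^2 .
\]
Summing the usual interpolation inequality over cubes of side $a\le\ell$ gives
\begin{equation}\label{interp}
\|\na^jf\|_w\lesssim a^{m-j}\|\na^mf\|_w+a^{-j}\|f\|_w\qquad(j\le m).
\end{equation}
Apply the ellipticity of $\cA$ to $w^{1/2}f$, and estimate the commutators by \eqref{interp} with $a$ a small multiple of $\ell$. This yields
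\begin{equation}\label{garding}
\kappa\int wf\cdot\cA f\ge c_0\,\sd(f)^2-C_0\kappa\ell^{-2m}\|f\|_w^2,
\end{equation}
where $c_0,C_0>0$ are independent of $\Lambda$.

We say that $f$ has \emph{size} $(\mathsf a,\mathsf e)$ if, up to constants,
\[
f=f_*+\kappa^{1/2}\sum_{j=0}^m\ell^{j-m}\na^jf_j,\qquad\|f_*\|_w\le\mathsf a,\quad\|f_j\|_w\le\mathsf e.
\]
In that case $|\int wUf|\lesssim\mathsf a\|U\|_w+\mathsf e\,\sd(U)$ for every $U$. A size for $w_4$ is also a size for each $w_i$. We will use three rules.
\begin{enumerate}
\item[(S1)] If $|\na^j\beta|\le\beta_*\ell^{-j}$ for $j\le m$, then multiplication by $\beta$ multiplies the size by $\beta_*$.
\item[(S2)] The term $\kappa\na^{2m}f$ has size $(0,\sd(f))$.
\item[(S3)] For $1\le a\le2m$, the term $\kappa\fc_a\na^{2m-a}f$ has size $h^{1/2}(\sd(f)+\|f\|_w)\,(t^{-2},t^{-1})$.
\end{enumerate}
The first two follow from the Leibniz rule and the definition. For the third, \eqref{interp} on cubes of side $h^{1/2}$ gives $\kappa^{1/2}\|\na^jf\|_w\lesssim h^{1/2}(\sd(f)+\|f\|_w)$ for $j<m$. We use (S1) and the component $f_m$ if $a\le m$, and the component $f_*$ if $a>m$.

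\section{Bilinear estimates}\label{sec:bilinear}
In this section and the next, $\phi=\psi+v$ on $[1,T]\times\R^3$, where $v$ is decaying, and $N\ge4m$ is even. The background $\psi$ will be either $\phi_M$ or the exact solution. With $u_I=\Pi_iZ^Iv$ and the weight $w_i$, define
\begin{gather*}
X_{N,i}=\|[v]_{N,i}\|_{w_i},\qquad
\DD_{N,i}^2=\sum_{|I|\le N}\ell_I^2\bigl(\sd(\dd u_I)^2+\|\rho^{-1/2}\db u_I\|_{w_i}^2\bigr),\\
\NN_{N,i}(T_0,t)=\sup_{[T_0,t]}X_{N,i}+\|\DD_{N,i}\|_{L^2(T_0,t)},\qquad Y=X_{N,4}+t^{1/2}\DD_{N,4}.
\end{gather*}
By Lemma \ref{basic}(III), \eqref{gain} and $|\dd\Pi_i|\lesssim s^{-1}$,
\begin{equation}\label{equiv}
\sum_{|I|\le N}\ell_I\|\dd u_I\|_{w_i}\lesssim X_{N,i}\lesssim\sum_{|I|\le N}\ell_I\|\dd u_I\|_{w_i}+\mathbf 1_{i\le3}\,t^{-2c}X_{N,4}.
\end{equation}
Factors carrying few derivatives are measured by
\[
B_j(t)=\sup_x\ s\rho^{1/5}\bigl([\psi]_{N+1,j}+[v]_{N/2+2m+1,j}\bigr).
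\]
We assume that
\begin{equation}\label{Bass}
B_4\lesssim\eps_1t^{1/20},\qquad\text{and hence}\qquad|\phi|_{N/2+2m+1}\lesssim\eps_1s^{-1/10}.
\end{equation}
Let $\tilde Z=Z$, except that $\tilde S=S+2$, and define $Q_I$ by
\[
\tilde Z^I\bigl(\EE[\psi+v]-\EE[\psi]\bigr)=g^{\alpha\beta}\dd_\alpha\dd_\beta Z^Iv+Q_I .
\]
The next lemma says that ranks add in resonant interactions. It uses Lorentz covariance only, and not the gauge condition.

\begin{lemma}\label{bilinear}
For $|I|\le N$ we have $\ell_I|\Pi_iQ_I|\lesssim\mathcal B_i$, where
\[
\mathcal B_i=s^{-1}\rho^{-1/5}\Bigl(\sum_{j+l=i}B_j[v]_{N,l}+B_4\sum_{|I'|\le N}\ell_{I'}|\db Z^{I'}v|\Bigr)+B_4s^{-6/5}[v]_N .
\]
Moreover, with $\Sigma_i=\sum_{j+l=i}B_jX_{N,l}$,
\begin{equation}\label{Bnorm}
\|\mathcal B_i\|_{w_i}\lesssim t^{-1}\Sigma_i+\eps_1t^{-11/10}Y .
\end{equation}
\end{lemma}
\begin{proof}
The quadratic part of $\EE$ is built from the Lorentz covariant bilinear operators $F(\eta)(\dd f,\dd f')$ and $f^{\alpha\beta}\dd_\alpha\dd_\beta f'$. Each $\tilde Z$ acts on them by the Leibniz rule, placing $Z$ on either argument. Also $\tilde Z\Box=\Box Z$.

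Let $r\ge t/2$, write $L^\flat=(L_\alpha)$, and put $\mathsf Q(X,X')=F(\eta)(L^\flat\otimes X,L^\flat\otimes X')$. Pullback by the boost $L\mapsto e^aL$, $\underline L\mapsto e^{-a}\underline L$ multiplies $L^\flat$ by $e^{-a}$, and multiplies a component of rank $j$ by $e^{(2-j)a}$. Suppose $X$ and $X'$ have pure ranks $j$ and $l$. By covariance the pullback multiplies $\mathsf Q(X,X')$ by $e^{(2-j-l)a}$, so this tensor has pure rank $j+l$ or vanishes. Hence \eqref{split} gives
\[
|\pi_iF(\eta)(\dd f,\dd f')|\lesssim\sum_{j+l=i}|\pi_j\dd f||\pi_l\dd f'|+|\db f||\dd f'|+|\dd f||\db f'| .
\]
Similarly $f^{\alpha\beta}\dd_\alpha\dd_\beta f'=f(L,L)\dd_t^2f'+O(|f||\db\dd f'|)$, and Lemma \ref{basic}(I) gives
\[
|\pi_i(f^{\alpha\beta}\dd_\alpha\dd_\beta f')|\lesssim[f]_{0,0}[f']_{1,i}+\frac\rho s[f]_0[f']_1 .
\]

Every quadratic term of $Q_I$ contains a factor $v$, and its other factor is either $\psi$ or a factor $v$ with at most $N/2$ fields. We bound this other factor by the $B_j$. When it carries $\db$, we use $|\db f|\lesssim\frac\rho s[f]_1$, which leads to the last term of $\mathcal B_i$. No derivative is lost, because $\dd^2Z^{I'}v$ occurs in $Q_I$ only with $|I'|<|I|$. For $r<t/2$ we have $\rho\simeq s$, and all quadratic terms are bounded by the last term of $\mathcal B_i$. By Lemma \ref{basic}(I) and \eqref{Bass}, the cubic and higher terms are bounded by
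\[
\rho\,(B_4s^{-1}\rho^{-1/5})^2[v]_N\lesssim B_4s^{-6/5}[v]_N .
\]
Finally, \eqref{Bnorm} follows from $\rho^{-2/5}w_i\lesssim w_l$, from $s^{-1}\rho^{3/10}\lesssim t^{-7/10}$ and from \eqref{Bass}.
\end{proof}

\section{Energy estimates with numerical dissipation}\label{sec:energy}
We now fix
\[
N_1=6m+10,\quad N_2=8m+12,\quad A=2m+4,\quad J=60m(N_2+A+2),\quad\theta=(h/s)^{1/120m}.
\]
Note that $\theta\le\eps t^{-6c}$. Call $v$ \emph{resolved} if every function $f=\ell_I\na^l\dd(\Pi_iZ^Iv)$ with $|I|\le N_2$, $l\le m$ and $i\le4$ satisfies
\begin{equation}\label{resolved}
\|(h\na)^jf\|_B\lesssim\theta\|f\|_B+(h/s)^A,\qquad1\le j\le J+1,
\end{equation}
at each time and on each unit ball $B$. Here $\|\cdot\|_B$ stands for both the $L^2(B)$ and the $L^\infty(B)$ norm, and $s$ is evaluated at the center of $B$. When $\kappa=h^p$, the contribution of $(h/s)^A$ to a weighted norm is $O(\sn)$, where $\sn=\kappa t^{-3}$.

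For a source $f$, let $\|f\|_{N,[T_0,t]}$ be the infimum of $\|\mathsf a\|_{L^1(T_0,t)}+\|\mathsf e\|_{L^2(T_0,t)}$ over all pairs such that $\ell_IZ^If$ has size $(\mathsf a,\mathsf e)$ for the weight $w_4$ whenever $|I|\le N$.

\begin{proposition}\label{energy}
Assume \eqref{Bass}. If $\kappa>0$, assume also that $N\le N_2$ and that $v$ is resolved. Suppose that
\begin{equation}\label{veq}
\EE[\psi+v]-\EE[\psi]-2\kappa\cA\dd_tv=f .
\end{equation}
Put $\zeta_i=1$ for $i\le3$ and $\zeta_4=\eps_1$. Then for $1\le T_0\le t\le T$,
\begin{equation}\label{enest}
\NN_{N,i}(T_0,t)\lesssim X_{N,i}(T_0)+\int_{T_0}^t\Sigma_i\,\frac{dt'}{t'}
+\zeta_i\sup_{T_0\le t'\le t}\frac{\NN_{N,4}(1,t')}{(t')^c}+\|f\|_{N,[T_0,t]}+\frac\kappa{T_0}.
\end{equation}
\end{proposition}
\begin{proof}
Fix $i$. Write $w=w_i$ and $u=u_I$, and let $\DD_I^2$ be the summand with index $I$ in $\DD_{N,i}^2$. Let $(\mathsf a_f,\mathsf e_f)$ be a pair as in the definition of the norm of $f$. We call a term acceptable if, after multiplication by $\ell_I$, it has size $(\mathsf a,\mathsf e)$, where
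\[
\mathsf a=t^{-1}\Sigma_i+\zeta_it^{-1-2c}Y+\mathsf a_f+\sn,\qquad
\mathsf e=\zeta_it^{-1/2-2c}Y+\mathsf e_f+\sn .
\]

\emph{Step 1: the equation for $u$.} Apply $\Pi_i\tilde Z^I$ to \eqref{veq}. The term $\Pi_iQ_I$ is acceptable by Lemma \ref{bilinear}. The commutator of $\Pi_i$ with $g^{\alpha\beta}\dd_\alpha\dd_\beta$ vanishes for $i=4$. For $i\le3$, the matrix $\Pi_i$ depends only on $\omega$ when $r\ge t/2$, so
\[
\ell_I\bigl|[g^{\alpha\beta}\dd_\alpha\dd_\beta,\Pi_i]Z^Iv\bigr|\lesssim s^{-1}\ell_I|\db Z^Iv|+s^{-1}\Bigl(\frac\rho s+|\phi|\Bigr)[v]_N .
\]
This is acceptable by \eqref{gain} and \eqref{Bass}.

In the dissipative term use Lemma \ref{comm}, and move $\Pi_i$ inside the derivatives. Besides $\kappa\cA\dd_tu$, we obtain terms $\kappa\fc_0\na^{2m}\dd u_{I'}$ with $|I'|<|I|$, and terms
\[
\kappa\fc_a\na^{2m-a}\dd Z^{I'}v\quad(a\ge1),\qquad\kappa\fc_{2m+1}Z^{I'}v .
\]
The displayed terms are acceptable, the first by (S3) and the second directly.

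Now divide by $g^{00}$ and write $-g^{\alpha\beta}/g^{00}=\eta^{\alpha\beta}+H^{\alpha\beta}$. Then $H^{00}=0$, and
\begin{equation}\label{H}
H^{\alpha\beta}=-\phi^{\alpha\beta}+O(\phi)\eta^{\alpha\beta}+O(\phi^2).
\end{equation}
The division produces a term $O(\phi)\kappa\cA\dd_tu$, which is acceptable by (S1), (S2) and \eqref{Bass}. The term $\kappa^2\cA^2u$ has the form $\kappa\na^{2m}(h\na)^p\na u$, so it is acceptable by (S2) and \eqref{resolved}. Therefore
\begin{equation}\label{ueq}
\ell_I\Bigl((\dd_t+\kappa\cA)^2u-\Delta u-H^{\alpha\beta}\dd_\alpha\dd_\beta u\Bigr)
\quad\text{has size}\quad\Bigl(\mathsf a,\ \mathsf e+\sum_{|I'|<|I|}\DD_{I'}\Bigr).
\end{equation}

\emph{Step 2: the multiplier.} Let $U_0=(\dd_t+\kappa\cA)u$ and $U=(U_0,\na u)$. The difference $U_0-\dd_tu$ has the form
\[
(h\na)^p\na u=h^{1/2}\kappa^{1/2}(h\na)^{m-1}\na^m\na u .
\]
By \eqref{resolved}, we may thus replace $\dd_tu$ by $U_0$, and conversely, in $\ell_I\|\dd u\|_w$ and in $\DD_I$. The cost is a constant factor and an additive error $O(\sn)$.

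We pair \eqref{ueq} with $\ell_IwU_0$. Apart from the factor $\ell_I^2$, the constant coefficient terms give
\[
\frac12\frac d{dt}\|U\|_w^2-\frac12\int\dd_tw\,|U|^2+\int U_0\,\na w\cdot\na u+\kappa\int wU\cdot\cA U .
\]
Let $w'\simeq w/\rho$ be the derivative of $w$ with respect to $q$. Then $\na w=w'\na q$, and the condition $zW'\ge-2bW$ gives
\[
\dd_tw\le w'\dd_tq-2b\frac{\dot\ell}\ell w .
\]
The terms containing $w'$ have a nonnegative sum, because $|\na q|\le-\dd_tq$. For $r\ge t/2$ this sum equals $\frac12w'|\na u+\omega U_0|^2$. In view of \eqref{ell}, we can now fix $\Lambda$ so large that $b(\dot\ell/\ell)\|U\|_w^2$ absorbs the last term of \eqref{garding}. So the three integrals together, multiplied by $\ell_I^2$, control $\DD_I^2$ up to $O(\sn^2)$.

We turn to the term with $H$. Since $H^{00}=0$, it has the form $H\na\dd u$. After $m-1$ integrations by parts, its pairing with $w\kappa\cA u$ is $O(\eps_1\sd(\dd u)^2)$, which is absorbed. Its pairing with $w\dd_tu$ is
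\begin{multline*}
-\int w\,\dd_tu\,H^{\alpha\beta}\dd_\alpha\dd_\beta u=\frac12\frac d{dt}\int wH^{jl}\dd_ju\,\dd_lu\\
+\int\dd_\alpha(wH^{\alpha\beta})\dd_\beta u\,\dd_tu-\frac12\int\dd_t(wH^{\alpha\beta})\dd_\alpha u\,\dd_\beta u .
\end{multline*}
For $r\ge t/2$ we have $\dd_\alpha w=w'L_\alpha+O(w/t)$. By \eqref{split}, \eqref{H} and $\eta^{\alpha\beta}L_\alpha L_\beta=0$, the last two integrands are bounded by $w|\dd u|$ times
\[
\Bigl([\phi]_{0,0}+\rho[\phi]_0^2+\frac\rho s[\phi]_1+t^{-1}|\phi|\Bigr)|\dd u|+[\phi]_0|\db u| .
\]
The same bound holds trivially for $r<t/2$. Multiplied by $\ell_I$, this expression is $\lesssim\mathcal B_i+\eps_1t^{-11/10}[v]_N$, whose norm is $O(\mathsf a)$.

\emph{Step 3: summation.} Set $e_I=\ell_I^2\int w(|U|^2+H^{jl}\dd_ju\,\dd_lu)$. If $Z^I$ contains a translation, differentiating $\ell_I^2$ produces a further term $O(\kappa\ell^{-2m}e_I)$. In this case $Z^I$ is a combination of words $\dd_\alpha Z^{I'}$ with $|I'|<|I|$ and $\ell_I=\ell\,\ell_{I'}$. Using \eqref{dt} when $\alpha=0$, we get
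\[
\ell_I|\dd u_I|\lesssim\ell\sum_{|I'|<|I|}\ell_{I'}|\na\dd u_{I'}|+\frac\ell s[v]_N .
\]
The further term is therefore $\lesssim\sum_{|I'|<|I|}\DD_{I'}^2+\kappa t^{-2}X_{N,4}^2+\sn^2$. Altogether, for some $c_1>0$,
\[
\dot e_I+c_1\DD_I^2\lesssim\mathsf a\,(e_I^{1/2}+\sn)+\mathsf e^2+\sum_{|I'|<|I|}\DD_{I'}^2 .
\]
Multiply by $\mu^{|I|}$, where $\mu>0$ is a small constant, and sum over $I$. The last sum is absorbed. By integration and \eqref{equiv}, it remains to bound $\|\mathsf a\|_{L^1}+\|\mathsf e\|_{L^2}$. On a dyadic piece of $[T_0,t]$ with right endpoint $t'$, the terms containing $Y$ contribute $O(\zeta_i(t')^{-2c}\NN_{N,4}(1,t'))$. Summing over the pieces proves \eqref{enest}.
\end{proof}

\section{Error representation}\label{sec:rep}
In the lattice variable $y=x/h$, the unknown $\su^n=(\phi^n,hk^n)$ satisfies $\su^{n+1}=\Phi(\su^n)$. The map $\Phi$ is smooth, has a finite stencil and does not depend on $h$. Every small constant state $(\phi_*,0)$ is a fixed point. We write $\sD$ for the undivided forward differences in $y$.

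\subsection{Local smoothing}
\begin{lemma}\label{smooth}
There exist $\eps_0>0$ and, for each $K$, a constant $C_K$ with the following property. Let $|\phi_*|\le\eps_0$, let $P\ge C_K$ be an integer, and put $z^n=\su^n-(\phi_*,0)$. Suppose that $|z^{n_0}|\le P^{-11}$ within distance $C_KP$ of $y$. Then $\su^n$ is defined near $y$ for $n_0\le n\le n_0+KP$, and at $n=n_0+KP$,
\begin{equation}\label{smoothing}
|\sD^jz^n(y)|\lesssim P^{-5-j/2m}\qquad(0\le j\le K).
\end{equation}
If also $|\sD^jz^{n_0}|\le P^{-8-j/2m}$ on the same ball for $j\le K$, then \eqref{smoothing} holds for all $n_0\le n\le n_0+KP$.
\end{lemma}
\begin{proof}
The linearization $\mathsf G$ of $\Phi$ at $(\phi_*,0)$ acts on each tensor component by a $2\times2$ symbol. We claim that its spectral radius is at most $1-c_2|\xi|^{2m}$ for some $c_2>0$. For small $\xi$ the eigenvalues are $\mathsf R(\lambda(i\varpi_\pm-\sigma d))$. Here $\varpi_\pm$ is real, because the differences are centered, and $\varpi_\pm=\pm|\xi|(1+O(\eps_0+|\xi|))$. The modulus of these eigenvalues is thus
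\[
1-\lambda\cA(\xi)+O\bigl((\eps_0+|\xi|)|\xi|^{2m}\bigr).
\]
For the other $\xi$ the claim follows from \eqref{kreiss} by continuity.

By Schur triangularization, $|\mathsf G(\xi)^n|\lesssim(1+n)e^{-c_2n|\xi|^{2m}}$. The kernel of $\sD^j\mathsf G^n$ is supported on $O((1+n)^3)$ points. Parseval's identity and Cauchy--Schwarz then give the crude bound
\[
\|\sD^j\mathsf G^n\|_{\ell^\infty\to\ell^\infty}\lesssim(1+n)^{3-j/2m}.
\]
Write $z^{n+1}=\mathsf Gz^n+\mathsf N(z^n)$, where $\mathsf N$ is smooth, local and vanishes to second order. We work in the domain of determinacy of the initial ball. Duhamel's formula gives $|z^n|\lesssim P^{-8}+P^4\max_{n'<n}|z^{n'}|^2$. Hence $|z^n|\lesssim P^{-8}$ throughout.

Suppose that \eqref{smoothing} holds in this domain up to order $j$, for all $n\ge n_0+jP$. By the chain rule, $|\sD^{j+1}\mathsf N(z^n)|\lesssim\max|\sD^j\mathsf N(z^n)|\lesssim P^{-10-j/2m}$ for these $n$. For $n\ge n_0+(j+1)P$, Duhamel's formula from the step $n_0+jP$ gives
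\[
|\sD^{j+1}z^n|\lesssim P^{3-(j+1)/2m}P^{-8}+P^4P^{-10-j/2m}\lesssim P^{-5-(j+1)/2m}.
\]
This proves the first assertion by induction. For the second, use Duhamel's formula from $n_0$ at every order, and let the differences in the linear term fall on $z^{n_0}$.
\end{proof}

\subsection{The modified equation}
Fix an even $K$ which is large in terms of $J$. We call the iterates \emph{regular up to step $n_*$} if for $n\le n_*$ they are defined and, with $\theta$ evaluated at $(t_n,x)$,
\begin{equation}\label{regular}
|\phi^n|\le\eps_0,\qquad|hk^n|\le\theta^2,\qquad|\sD^j\su^n|\le\theta^{2j+2}\quad(1\le j\le K).
\end{equation}
The truncation error will be a sum of monomials
\begin{equation}\label{mono}
h^j\beta(\phi^h)\prod_{a=1}^l\na^{j_a}\dd\phi^h,\qquad p\le j\le J,\quad l\ge1,
\end{equation}
with smooth coefficients $\beta$. The \emph{weight} of \eqref{mono} is $\sum_a(j_a+1)$. From now on $\phi$ denotes the exact solution, which exists at least near $t=1$.

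\begin{proposition}\label{modified}
Suppose the iterates are regular up to step $n_*\ge1$. There is a smooth $\phi^h$ on $[1,t_{n_*}]\times\R^3$ with the following properties, the constants being independent of $n_*$.
\begin{enumerate}
\item[(i)] At the grid points, $\phi^n=\phi^h$ and $k^n=\dd_t\phi^h+\mathcal K+O((h/s)^A)$. Here $\mathcal K$ is a fixed sum of monomials \eqref{mono} of weight $j+1$.
\item[(ii)] We have
\begin{equation}\label{modeq}
\EE[\phi^h]-2h^p\cA\dd_t\phi^h=\mathcal R+\mathsf r,\qquad|\mathsf r|_{N_2}\lesssim(h/s)^A .
\end{equation}
Here $\mathcal R$ is a fixed sum of monomials \eqref{mono} of weight $j+2$, in which $\beta(0)=0$ whenever $l=1$ and $j=p$.
\item[(iii)] The tensor $\phi^h-\phi_M$ is resolved and decaying.
\item[(iv)] At $t=1$ we have $\phi^h=\phi_0$, and $|\dd^\alpha(\phi^h-\phi)|\lesssim h^p\langle x\rangle^{-2-|\alpha|}$ for $|\alpha|\le N_2+1$.
\end{enumerate}
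\end{proposition}
\begin{proof}
In the first two steps we work in lattice units, with time variable $\tau=(t-t_n)/h$.

\emph{Step 1: formal series.} Consider polynomials in the derivatives $\na^j\sV_1$ ($j\ge1$) and $\na^j\sV_2$ ($j\ge0$) of a pair $\sV=(\sV_1,\sV_2)$, with coefficients smooth in $\sV_1$. Give $\na^j\sV_1$ the weight $j$ and $\na^j\sV_2$ the weight $j+1$. A pair of such polynomials has \emph{degree} $j$ if its entries have weights $j$ and $j+1$. Taylor expansion turns $\Phi(\sV)-\sV$ into a formal series of terms of degree at least one.

There is a unique formal vector field $\FF=\sum_{j\ge1}\FF_j$, with $\FF_j$ of degree $j$, whose formal flow at time $\lambda$ is $\Phi$. Indeed, the degree $j$ part of this flow is $\lambda\FF_j$ plus an expression in $\FF_1,\dots,\FF_{j-1}$. In the expansion of a Runge--Kutta step, the terms with $\lambda^j$ have degree at least $j$. Since the method has order $p$, the series $\FF$ agrees with the expansion of \eqref{semi} through degree $p$. Thus $\FF_1$ is the right-hand side of \eqref{first}, and $\FF_j=0$ for $1<j<2m$.

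The linearization of $\FF$ at $0$ is $\lambda^{-1}\log\mathsf R(\lambda\mathsf L)$, where $\mathsf L$ is the linearization of \eqref{semi}. The errors of the centered differences have degree at least $2m+1$, and the degree one part of $\mathsf L$ has square $\Delta$. It follows that the linearization of $\FF_{2m}$ is $-\cA$.

Along the formal flow, $\dd_\tau\sV_1$ equals $\sV_2$ plus terms of weight at least $2m$. We solve this recursively for $\sV_2$, giving $\dd_\tau\sV_1$ the weight one, and substitute into the formula for $\dd_\tau^2\sV_1$. The result is a pair of formal identities
\begin{equation}\label{formal}
\sV_2-\dd_\tau\sV_1=(\text{weight}\ge2m),\qquad
\EE[\sV_1]-2\cA\dd_\tau\sV_1=(\text{weight}\ge2m+1).
\end{equation}
Their right sides involve only spatial derivatives of $\sV_1$ and $\dd_\tau\sV_1$. Through weight $2m+1$, the linearized equation is $(\dd_\tau+\cA)^2\sV_1=\Delta\sV_1$. So the second right side has no linear term of weight $2m+1$.

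\emph{Step 2: gluing.} Patching local Lagrange interpolants of degree $K$ by a partition of unity gives an interpolation operator $\mathcal I$ with smooth output. It reproduces polynomials, so $|\na^j\mathcal I\su|\lesssim\max|\sD^j\su|$ for $j\le K$, the maximum being over nearby points. Let $\sV^0$ be the rescaled initial data, and let $\sV^n=\mathcal I\su^n$ for $n\ge1$. By \eqref{regular}, a polynomial of weight $j$ evaluated at $\sV^n$ is $O(\theta^{2j})$.

Write $\approx$ for equality up to $O(\theta^{2J})$, together with as many derivatives as are used below. Their number is bounded in terms of $J$, so they are available. By Taylor's theorem, a formal identity truncated at degree $J$ holds at $\sV^n$ in the sense of $\approx$. Moreover $\sV^{n+1}\approx\Phi(\sV^n)$, where $\Phi$ acts on functions on $\R^3$ by the same formula. Indeed, the difference has derivatives $O(\theta^{2J})$ from order $J$ on. It vanishes on $\Z^3$, so its lower derivatives obey the same bound.

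Let $\Psi_\tau$ be the formal flow truncated at degree $J$. The group law gives $\Psi_{\tau-\lambda}[\sV^{n+1}]\approx\Psi_\tau[\sV^n]$. For $0\le\tau\le\lambda$ define
\[
\sV=(1-\chi(\tau/\lambda))\,\Psi_\tau[\sV^n]+\chi(\tau/\lambda)\,\Psi_{\tau-\lambda}[\sV^{n+1}].
\]
These pieces form a smooth function which interpolates the iterates. We let $\phi^h$ be its first entry. Since $\sV\approx\Psi_\tau[\sV^n]$, the truncations of \eqref{formal} hold for $\sV$ in the sense of $\approx$. Returning to the variables $(t,x)$ gives (i) and (ii), because $(s/h)^{N_2+2}\theta^{2J}=(h/s)^A$.

\emph{Step 3: the remaining properties.} Let $f$ be as in \eqref{resolved}, with $v=\phi^h-\phi_M$, and let $K'=K/2$. By construction, $|(h\na)^{K'}f|\lesssim(s/h)^{2N_2}\theta^{2K'}$. Interpolation on $B$ at the length scale $h/\theta\le1$ gives
\[
\|(h\na)^jf\|_B\lesssim\theta^j\|f\|_B+\theta^{j-K'}\|(h\na)^{K'}f\|_B .
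\]
For large $K$ this implies \eqref{resolved}.

For fixed $h$, one application of $\Phi$ preserves the finiteness of \eqref{data}, and $\sV^n-\Phi^n(\sV^0)=O(r^{-K})$ at infinity, with its derivatives. Since $1/r$ is harmonic, it follows that $\phi^h-\phi_M$ is decaying. Finally, $\sV=\Psi_\tau[\sV^0]$ near $t=1$. Hence $\dd^\alpha(\phi^h-\phi)(1)$ is a sum, over $j\ge p$, of $h^j$ times polynomials of weight $|\alpha|+j$ in the data. This gives (iv).
\end{proof}

\section{Local error analysis}\label{sec:local}
Let $\phi^h$ be as in Proposition \ref{modified}, and let $\kappa=h^p$ and $v=\phi^h-\phi_M$. Then \eqref{veq} holds with $\psi=\phi_M$ and
\begin{equation}\label{source}
f=\mathcal R+\mathsf r-\EE[\phi_M]+2\kappa\cA\dd_t\phi_M .
\end{equation}
We assume no null structure for $\mathcal R$. Its terms either gain a factor $\theta$, which decays in time, or are controlled by the dissipation.

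\begin{lemma}\label{local}
Suppose that $\NN_{N_2,4}(1,t)\le\eps_1t^{5\delta}$ on $[1,T]$. Then for $T_0,t\in[1,T]$,
\begin{align}
\|f\|_{N_2,[T_0,T]}&\lesssim\eps T_0^{-c},\label{loc1}\\
\bigl\||\EE[\phi^h]|_{N_1}\bigr\|_{w_4}&\lesssim h^pt^{5\delta},\label{loc2}\\
\rho^2|\EE[\phi^h]|+|\mathcal K|&\lesssim h^pt^{5\delta}s^{-1}.\label{loc3}
\end{align}
\end{lemma}
\begin{proof}
We have $|\dd^j\phi_M|_N\lesssim\eps s^{-1-j}$. So Lemma \ref{basic}(II) gives
\begin{equation}\label{pt}
[\phi^h]_{N_2-3}+[v]_{N_2-3}\lesssim\eps_1t^{5\delta}s^{-1}\rho^{-1/2+2b}\lesssim\eps_1s^{-1/10}\rho^{-1}.
\end{equation}
By Lemma \ref{comm} and \eqref{resolved}, for $N\le N_2$ and $1\le j\le J+1$,
\begin{equation}\label{hgain}
\bigl\||(h\na)^j\dd v|_N\bigr\|_B\lesssim\theta\bigl\||\dd v|_N\bigr\|_B+(h/s)^A .
\end{equation}
In each product we write $\phi^h=\phi_M+v$. We put the factor $v$ carrying the most vector fields in $L^2$, and estimate the other factors by \eqref{pt} and \eqref{hgain}. If the factor in $L^2$ comes from $\beta(\phi^h)$, we use $|v|_N\le\rho[v]_N$.

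\emph{Proof of \eqref{loc1}.} Since $\Box\phi_M=0$ for $r\ge t/2$, the terms of $f$ without a factor $v$, including $\mathsf r$, are bounded in $|\cdot|_{N_2}$ by $\eps s^{-3}\mathbf 1_{r\le t/2}+\eps s^{-4}$. Their weighted norm is $O(\eps t^{-3/2})$.

A monomial of $\mathcal R$ with $l\ge2$ equals $h^{l-2}\beta(\phi^h)\prod_a(h\na)^{j_a}\dd\phi^h$, where either $l\ge3$ or some $j_a\ge1$. We gain a factor $\theta$ from $h|\dd\phi^h|_{N_2-3}\lesssim\theta$ in the first case, and from \eqref{hgain} in the second. The remaining terms of such a monomial therefore have norm $\lesssim\eps t^{-6c}t^{-1+10\delta}\le\eps t^{-1-2c}$.

A monomial with $l=1$ equals $\kappa\beta(\phi^h)\na^{2m}(h\na)^{j-p}\dd\phi^h$. With $\phi_M$ in the last factor it is bounded by $hs^{-4}(1+|v|_{N_2})$, which suffices. So suppose that the last factor is $v$. If more than $N_2/2$ fields fall on one factor $v$ coming from $\beta$, Lemma \ref{basic}(I) bounds the term by
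\[
\kappa\rho^{1-2m}t^{5\delta}s^{-1}[v]_{N_2}.
\]
Since $\kappa\rho^{1-2m}\le h/\ell\le(h/t)^{1/2m}$, its norm is again $O(\eps t^{-1-2c})$.

In the other terms, the factor produced by $\beta$ is a multiplier as in (S1). We have $\beta_*\lesssim1$ in general. If $j=p$, then $\beta(0)=0$ and so $\beta_*\lesssim\eps_1t^{-1/10}$. By Lemma \ref{comm}, this factor multiplies terms
\[
\kappa h^{j-p}\ell_{I'}\fc_a\na^{2m+j-p-a}\dd Z^{I'}v,\qquad|I'|\le N_2 .
\]
For $a>j-p$ we use (S3). For $a\le j-p$ we use (S2) and \eqref{resolved}, which gain a factor $\eps t^{-6c}$ when $j>p$. In every case the size is at most
\[
\bigl(\eps_1t^{-1-2c}Y,\ \eps_1t^{-1/2-2c}Y+\sn\bigr).
\]
Summing over dyadic time intervals gives $\|f\|_{N_2,[T_0,T]}\lesssim\eps T_0^{-2c}+\eps_1^2T_0^{5\delta-2c}$, which implies \eqref{loc1}.

\emph{Proof of \eqref{loc2} and \eqref{loc3}.} By \eqref{modeq}, $\EE[\phi^h]-\mathsf r$ is a sum of monomials \eqref{mono} of weight $j+2$. Keep $h^p$ in front, and attach the other powers of $h$ to the spatial derivatives as far as possible. This leaves $(2m+1-l)_+$ of the derivatives $\na$ without a factor $h$. Since $N_1+2m\le N_2$, \eqref{loc2} follows from \eqref{pt} and \eqref{hgain}. Pointwise, each of the remaining derivatives gains $\rho^{-1}$ by Lemma \ref{basic}(I). By \eqref{pt}, so does each factor after the first. Hence $|\EE[\phi^h]|\lesssim h^pt^{5\delta}s^{-1}\rho^{-2m}$. The same argument bounds $\mathcal K$.
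\end{proof}

\section{Proof of the main theorem}\label{sec:proof}
Let $v=\phi-\phi_M$ with $\kappa=0$, or $v=\phi^h-\phi_M$ with $\kappa=h^p$. In both cases \eqref{data}, the equation and Proposition \ref{modified}(iv) give $X_{N_2,4}(1)\lesssim\eps$. Suppose that on an interval $[1,T]$,
\begin{align}
\NN_{N_2,i}(1,t)&\le\eps_1t^{(i+1)\delta}\qquad(0\le i\le4),\label{b1}\\
X_{N_1,i}(t)&\le\eps_1t^{i\delta}\qquad\quad\ \ (1\le i\le4),\label{b2}\\
X_{N_1,0}(t)&\le\eps_1\ell^{1/5}.\label{b3}
\end{align}
We will show that these bounds then hold with $C\eps$ in place of $\eps_1$. By continuity they therefore hold wherever $v$ is defined.

\subsection{The triangular system}
Since $N_2/2+2m+1=N_1-3$, Lemma \ref{basic}(II) gives, for $N\in\{N_1,N_2\}$,
\[
B_j\lesssim\eps+\ell^{-1/5}X_{N_1,j}\lesssim\eps_1t^{j\delta}.
\]
So Proposition \ref{energy} applies with $\psi=\phi_M$. The source obeys \eqref{loc1} in both cases, since for $\kappa=0$ it is $-\EE[\phi_M]$.

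For $N=N_2$ we have $\Sigma_i\lesssim\eps_1^2t^{(i+1)\delta}$, and $\eps_1^2\le\eps$. Taking $i=4$ and $T_0=1$ in \eqref{enest} gives $\NN_{N_2,4}(1,t)\lesssim\eps t^{5\delta}$. For $N\in\{N_1,N_2\}$, estimate \eqref{enest} now reduces to
\begin{equation}\label{reduced}
\NN_{N,i}(T_0,t)\lesssim X_{N,i}(T_0)+\int_{T_0}^t\Sigma_i\,\frac{dt'}{t'}+\eps T_0^{-c/2}.
\end{equation}
This improves \eqref{b1} for all $i$.

Now let $N=N_1$ and $i\ge1$. The terms of $\Sigma_i$ with $l\ge1$ are $O(\eps_1^2t^{i\delta})$. So is the term with $l=0$, because \eqref{b3} and $X_{N_1,0}\lesssim X_{N_1,i}$ give
\[
B_iX_{N_1,0}\lesssim\eps X_{N_1,0}+\ell^{-1/5}X_{N_1,0}X_{N_1,i}\lesssim\eps_1X_{N_1,i}.
\]
Thus \eqref{reduced} improves \eqref{b2}. It remains to improve \eqref{b3}.

\subsection{The exact solution}
Let $\kappa=0$. We run the argument with $(N_1+4,N_2+8)$ in place of $(N_1,N_2)$, which changes nothing above. By the standard local theory, \eqref{E} has a smooth local solution with $v$ decaying, and it can be continued while $\phi$ is small and its first two derivatives are bounded. It satisfies $\Gamma_\mu=0$, by the constraints and the Bianchi identity \cite{CB}.

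The linearization of $\Gamma_\mu$ is $\mathcal C_\mu[\phi]=\dd^\alpha\phi_{\alpha\mu}-\frac12\dd_\mu\operatorname{tr}_\eta\phi$. Let $r\ge t/2$. There $\phi_M-\frac12\eta\operatorname{tr}_\eta\phi_M=\frac{4M}rdt^2$, so $\mathcal C[\phi_M]=0$ and $\mathcal C[v]=O(\phi\,\dd\phi)$. By \eqref{split},
\[
L^\mu\mathcal C_\mu[f]=-(\dd_tf)(L,L)+O(|\db f|).
\]
The operator $\mathcal C$ commutes with the fields $Z$, up to a multiple of $\mathcal C$ in the case of $S$. Hence for $|I|\le N=N_1+4$,
\[
|\pi_0\dd Z^Iv|\lesssim|\db Z^Iv|+|\mathcal C[v]|_N\lesssim\frac\rho s[v]_{N+1}+s^{-1/10}[v]_N+\eps s^{-3}.
\]
For $r<t/2$ the right side bounds $|\dd Z^Iv|$ trivially. By \eqref{gain} and \eqref{equiv},
\begin{equation}\label{LL}
X_{N_1+4,0}\lesssim t^{-2c}(X_{N_1+5,4}+\eps)\lesssim\eps t^{-c}.
\end{equation}
This improves \eqref{b3} and proves Theorem \ref{cts}. It also shows that
\begin{equation}\label{exactpt}
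[\phi]_{N_1+1,j}\lesssim\eps t^{j\delta}s^{-1}\langle q\rangle^{-1/2+2b}.
\end{equation}

\subsection{The error up to time $h^{-p}$}
Now let $v=\phi^h-\phi_M$ satisfy \eqref{b1}--\eqref{b3}, and set $e=\phi^h-\phi$. For $t\le\min\{T,h^{-p}\}$ we have $\ell\simeq1$, so the quantities $[\,\cdot\,]_{N,i}$ and $X_{N,i}$ for the two values of $\kappa$ are equivalent.

Apply Proposition \ref{energy} to $e$, with $\kappa=0$, $\psi=\phi$, $N=N_1$ and $f=\EE[\phi^h]$. By \eqref{exactpt}, \eqref{b2} and \eqref{b3}, we again have $B_j\lesssim\eps_1t^{j\delta}$. The initial norm is $O(h^p)$ by Proposition \ref{modified}(iv), and $\|f\|_{N_1,[1,t]}\lesssim h^pt^{1+5\delta}$ by \eqref{loc2}. Let $E_i$ be the supremum of $t^{-1-(5+i)\delta}\NN_{N_1,i}(1,t)$, computed for $e$, over this time interval. As $4\delta\le c$, \eqref{enest} gives
\[
E_4\lesssim h^p+\eps_1\sum_lE_l,\qquad E_i\lesssim h^p+\eps_1\sum_lE_l+E_4\quad(i\le3).
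\]
Hence every $E_i$ is $O(h^p)$. In particular,
\begin{equation}\label{err}
\|[e]_{N_1}\|_{w_4}\lesssim h^pt^{1+9\delta}\qquad(t\le\min\{T,h^{-p}\}).
\end{equation}

\subsection{The component of rank zero}
Put $T_1=h^{-1/2}$. For $t\le\min\{T,T_1\}$, \eqref{LL} and \eqref{err} give
\[
X_{N_1,0}(t)\lesssim\eps t^{-c}+h^pt^{1+9\delta}\lesssim\eps t^{-c}.
\]
After time $T_1$ we no longer appeal to the gauge condition. Since $\Sigma_0\lesssim\eps_1X_{N_1,0}$, estimate \eqref{reduced} with $T_0=T_1$ and Gronwall's inequality give
\[
X_{N_1,0}(t)\lesssim\eps h^{c/4}t^{C\eps_1}\le\eps h^{c/4}t^\delta .
\]
But $t\le h^{-p}\ell^{2m}$, so the right side is at most $\eps h^{c/4-p\delta}\ell^{2m\delta}\le\eps\ell^{1/5}$. This improves \eqref{b3}.

We conclude that \eqref{b1}--\eqref{b3} hold on $[1,t_{n_*}]$, with $C\eps$ in place of $\eps_1$, whenever the iterates are regular up to step $n_*$. By Lemma \ref{basic}(II), Proposition \ref{modified}(i) and \eqref{loc3}, for $n\le n_*$ we then have
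\begin{equation}\label{grid}
|\phi^n|\lesssim\eps s^{-1/2+3b},\qquad|k^n|+|D^+\phi^n|\lesssim\eps s^{-1+5\delta},\qquad
|k^n-\dd_t\phi^h|\lesssim h^pt_n^{5\delta}s^{-1}.
\end{equation}

\subsection{Global existence of the iterates}
The data are regular at step $0$. Suppose the iterates are regular up to step $n_*$, and let $n=n_*+1$ and $x\in h\Z^3$. Put $s=t_n+|x|$ and $P=\lfloor(s/h)^{1/30}\rfloor$. Then $P$ is large and $P^{-1/2m}\simeq\theta^2$. Also $Ph\ll s$, so $t+r\simeq s$ within $O(P)$ grid steps of $(t_n,x)$.

If $n>KP$, set $n_0=n-KP$ and $\phi_*=\phi^{n_0}(x)$. By \eqref{grid}, on the ball in Lemma \ref{smooth} we have $|z^{n_0}|\lesssim Phs^{-1/2}\le P^{-14}$. So the first assertion of that lemma applies.

If $n\le KP$, set $n_0=0$ and $\phi_*=\phi_0(x)$. By \eqref{data}, we have $|z^0|\lesssim Ph/s$ and $|\sD^jz^0|\lesssim(h/s)^j$ for $1\le j\le K$. So the second assertion applies.

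In either case \eqref{smoothing} implies \eqref{regular} at $(t_n,x)$, since the factor $P^{-5}$ absorbs the constants. By induction the iterates are regular at all steps. Hence $\phi^h$ is defined for all $t\ge1$, and \eqref{grid} proves \eqref{decay}.

\subsection{Uniform convergence}
By Lemma \ref{basic}(II) and \eqref{err}, $s|\dd e|\lesssim h^pt^{1+9\delta}$ for $t\le h^{-p}$. For all $t$, \eqref{pt} and \eqref{exactpt} give $s|\dd e|\lesssim t^{5\delta}$. Together with the last bound in \eqref{grid}, this proves \eqref{waveform} and the estimate for $k^n$ in \eqref{uniform}.

To estimate $e$ itself, we claim that
\begin{equation}\label{boxe}
|\Box e|\lesssim h^{p(1-6b)}s^{-1}\langle r-t\rangle^{-1-b}.
\end{equation}
Note that $\langle q\rangle\simeq\langle r-t\rangle$. The contribution of $\EE[\phi^h]$ obeys \eqref{boxe} by \eqref{loc3}, because $t^{5\delta}\le h^{-5p\delta}\ell^{1/2}$ and $\ell^{1/2}\rho^{-2}\le\langle q\rangle^{-3/2}$. What remains is the difference of the nonlinear terms of $\EE$ at $\phi^h$ and at $\phi$. For $t\le h^{-p}$ it is bounded by
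\[
([\phi]_1+[\phi^h]_1)[e]_1\lesssim h^pt^{1+14\delta}s^{-2}\langle q\rangle^{-1+4b}\lesssim h^pt^{6b}s^{-1}\langle q\rangle^{-1-b}.
\]
For $t\ge h^{-p}$ we estimate the two nonlinearities separately, each with its own value of $\kappa$:
\[
[\phi]_1^2+[\phi^h]_1^2\lesssim t^{10\delta}s^{-2}\langle q\rangle^{-1+4b}\lesssim t^{-1+6b}s^{-1}\langle q\rangle^{-1-b}.
\]
This proves \eqref{boxe}.

Since $e(1)=0$ and $|\dd_te(1)|\lesssim h^p\langle x\rangle^{-2}$, Kirchhoff's formula shows that the free evolution of the data of $e$ is $O(h^p)$. The forward fundamental solution is positive, so we may compare the rest with the solution for the radial source in \eqref{boxe}. Thus
\[
|e(t,x)|\lesssim h^p+\frac{h^{p(1-6b)}}r\int_1^t\int_{|r-t+t'|}^{r+t-t'}\langle r'-t'\rangle^{-1-b}\,dr'\,dt' .
\]
On the domain of integration $t'+r'\in[t-r,t+r]$, so the double integral is $O(r)$. Hence $|e|\lesssim h^{p(1-6b)}\le h^{p-\delta_0}$. This gives \eqref{uniform} and completes the proof of Theorem \ref{main}.\qed

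\end{document}
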